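\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{propositionA}{Proposition}
\newtheorem*{theoremA}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathfrak{a}}
\newcommand{\E}{\varepsilon}
\newcommand{\I}{\sqrt{-1}}

\title{A note on complex structures on\\ products with Inoue surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
Mitsumatsu \cite{Mi} and Mori \cite{Mo} obtained symplectic foliations by
spinning leaves along a closed $1$-form on a torus bundle.
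We use forms of a similar kind in complex geometry, and prove that
every closed stably parallelizable manifold of even dimension $d$
becomes a complex manifold when it is multiplied by $2d+2$ copies of
a fixed Inoue surface. This solves the stable form of Yau's existence
problem for such manifolds. It follows that every finite complex is a
retract of a compact complex manifold, and that the higher homotopy groups
of a compact complex manifold can be made to agree with those of any
finite complex up to any given degree.
\end{abstract}

\section{Introduction}
Yau \cite[Problem 52]{Yau} asked whether every closed almost complex
manifold of real dimension at least six carries a complex structure.
The general evidence for a positive answer consists of theorems which
prescribe one invariant at a time. Taubes \cite{Ta} realized every finitely
presented group as the fundamental group of a compact complex threefold
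(see also \cite{PP}). Bosio and Meersseman \cite{BM} realized arbitrary
torsion in the homology of $2$-connected compact complex manifolds.
A positive answer to Yau's problem would give much more. In particular it
would answer the following two questions affirmatively.
\begin{itemize}
\item[(A)] Given a closed stably almost complex manifold $M$, is there a
closed manifold $N$ such that $M\times N$ is complex?
\item[(B)] Is every finite simplicial complex a retract of a compact complex manifold?
\end{itemize}
As far as we know, (A) has been answered only for special families, such as
odd-dimensional spheres \cite{CE}, compact Lie groups, and the intersections
of quadrics in \cite{LV,Me,BM}. The twistor spaces of Taubes answer (B), up to
homotopy, for complexes of dimension two, and we know of no result covering all
complexes. In this note we settle (B) completely, and we settle (A) for all
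stably parallelizable manifolds.

Our construction has a parallel in Mori's analysis \cite{Mo} of Mitsumatsu's leafwise
symplectic foliation of $S^5$ \cite{Mi}. There a torus bundle of dimension three
carries a closed $1$-form $\nu$ and a non-closed $1$-form $\eta$ with
$\nu\wedge d\eta=0$ \cite[Proposition 2.4]{Mo}. The form $\nu$ may be multiplied
by a function of the remaining variables, and the resulting leaves spiral onto a
compact leaf. The simplest form with this behavior is $df+f\nu$, whose compact leaves
lie in $\{f=0\}$. Now suppose that the divisibility of $d\eta$ by $\nu$ takes the
sharp form $d\eta=-\nu\wedge\eta$. The spiraling form satisfies the same equation,
whatever the function $f$ is. Hence so does the complex form
\[
\eta+\I\,(df+f\nu),
\]
and this equation is an integrability condition. An Inoue surface $Y$ carries such a pair
$(\nu,\eta)$. We write $Y^r$ for the product of $r$ copies of $Y$.
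Taking one function $f_i$ for each copy, we reduce
the construction of a complex structure to an open condition on real functions.

\begin{propositionA}[Proposition~\ref{prop}]
Let $M$ be a closed manifold of even dimension $d$, and $\A\subset\R^r$ a linear
subspace of codimension $d$. Suppose that $F=(f_1,\dots,f_r):M\to\R^r$ is such that
$(p,a)\mapsto(e^{a_i}f_i(p))_i$ is a local diffeomorphism $M\times\A\to\R^r$.
Then $M\times Y^r$ has a complex structure for which the forms
$\eta_i+\I\,(df_i+f_i\nu_i)$ are of type $(1,0)$.
\end{propositionA}

The functions $f_i$ are allowed to change sign, and this makes the condition flexible.
We satisfy it by letting them rotate in pairs, like the
coefficients of the propeller in \cite[Example 2.5]{Mo}, a very large number of times.

\begin{theoremA}[Theorem~\ref{thm}]
Let $M$ be a closed stably parallelizable manifold of even dimension $d$.
Then $M\times Y^{2d+2}$ admits a complex structure. It can be chosen
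with affine transition maps, and in the homotopy class determined by any given
stable framing of $M$.
\end{theoremA}

In \S 4 we deduce the answer to (B), together with a version for aspherical manifolds.
We also show that a closed simply connected manifold is a direct factor of a
closed affine manifold if and only if it is stably parallelizable.
We do not solve Yau's problem itself, and we leave (A) open for
manifolds with non-trivial stable tangent bundle.

\section{Definitions and statement of result}
All manifolds are smooth and connected. An {\em affine structure} is an atlas with values
in $\R^n$ whose transition maps are locally affine. A {\em complex affine structure} is
an atlas with values in $\C^n$ whose transition maps are locally complex affine. In particular
it is a complex structure.

\begin{definition}[Inoue \cite{In}]
Fix $A\in SL(3,\Z)$ with a real eigenvalue $\lambda>1$ and non-real
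eigenvalues $\mu,\overline\mu$, for example the companion matrix of $x^3-x-1$.
Identify $\R^3$ with $\R\times\C$ so that $A(x,z)=(\lambda x,\mu z)$, and let
$L\subset\R\times\C$ be the lattice corresponding to $\Z^3$.
Let $\Gamma$ be the group of diffeomorphisms of
$\widetilde Y=\R\times\C\times\R\ni(x,z,t)$ generated by the translations of $(x,z)$ by
$L$ and by
\[
\gamma(x,z,t)=(\lambda x,\ \mu z,\ t+\log\lambda).
\]
The {\em Inoue surface} is $Y=\widetilde Y/\Gamma$. It is the mapping torus of $A$ acting
on $T^3$. Choosing $\kappa\in\C$ with $e^{\kappa\log\lambda}=\mu$, we get the forms
\[
\nu=dt,\qquad \eta=e^{-t}dx,\qquad \zeta=e^{-\kappa t}dz
\]
on $Y$. The forms $\nu$, $\eta$, $\Re\zeta$, $\Im\zeta$ are a coframe, and we have
$d\nu=0$ and $d\eta=-\nu\wedge\eta$.
On $Y^r$ we mark the objects coming from the $i$-th factor with the index $i$.
\end{definition}

\begin{remark}
The contact form on the $Sol$-manifolds of \cite{Mo} is a sum of
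two forms $\eta_\pm$ with $d\eta_\pm=\pm\nu\wedge\eta_\pm$. We need only one
of them. In $Y$ the other is replaced by the complex form $\zeta$, which needs no partner.
\end{remark}

\begin{definition}
Let $M$ be a closed $d$-manifold and $\A\subset\R^r$ a linear subspace of
codimension $d$. We call a smooth map $F=(f_1,\dots,f_r):M\to\R^r$ an
{\em $\A$-transversal} if the linear map
\begin{equation}
B_p:T_pM\oplus\A\to\R^r,\qquad B_p(X,a)=\bigl(df_i(X)+a_if_i(p)\bigr)_{i=1,\dots,r}
\label{B}
\end{equation}
is an isomorphism for each $p\in M$. Equivalently, the map
\begin{equation}
M\times\A\to\R^r,\qquad (p,a)\mapsto\bigl(e^{a_i}f_i(p)\bigr)_{i=1,\dots,r}
\label{dev}
\end{equation}
is a local diffeomorphism.
\end{definition}

\begin{example}\label{ex}
\begin{itemize}
\item[(i)] The inclusion $S^d\subset\R^{d+1}$ is an $\A$-transversal for
$\A=\R\cdot(1,\dots,1)$.
\item[(ii)] On the torus $(\R/2\Z)^D\ni(\varphi_1,\dots,\varphi_D)$ put
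$f_{2j-1}=\cos\pi\varphi_j$ and $f_{2j}=\sin\pi\varphi_j$.
This product of propellers is an $\A$-transversal for
$\A=\{a\in\R^{2D}\mid a_{2j-1}=a_{2j}\ (\forall j)\}$.
\end{itemize}
\end{example}

\begin{proposition}\label{prop}
Let $F:M\to\R^r$ be an $\A$-transversal on a closed manifold of even dimension $d$.
Take a real linear surjection $\ell=(\ell_1,\dots,\ell_{d/2}):\R^r\to\C^{d/2}$ with
kernel $\A$. Then $M\times Y^r$ has a complex affine structure
for which
\begin{equation}
\eta_i+\I\,(df_i+f_i\nu_i),\qquad \zeta_i\quad(1\le i\le r),\qquad
\ell_j(\nu_1,\dots,\nu_r)\quad(1\le j\le d/2)
\label{coframe}
\end{equation}
is a global basis of the $(1,0)$-forms.
\end{proposition}

\begin{proof}
On $M\times\widetilde Y^r$ we put $w_i=x_i+\I\,e^{t_i}f_i(p)$ and
\[
\Phi=\bigl(w_1,\dots,w_r,\ z_1,\dots,z_r,\ \ell(t_1,\dots,t_r)\bigr):
M\times\widetilde Y^r\to\C^r\times\C^r\times\C^{d/2}.
\]
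Both sides have real dimension $d+4r$, and
$e^{-t_i}dw_i=\eta_i+\I\,(df_i+f_i\nu_i)$.
Take a vector in the kernel of $d\Phi$. Its $x_i$- and $z_i$-components vanish.
Its $t$-component $a$ lies in $\ker\ell=\A$, and its $M$-component $X$
satisfies $B_p(X,a)=0$. So the vector is zero, and $\Phi$ is a local diffeomorphism.

The lattice of the $i$-th factor translates $(w_i,z_i)$ by constants.
The generator $\gamma_i$ multiplies $w_i$ by $\lambda$, multiplies $z_i$ by $\mu$,
and translates $\ell(t)$ by a constant. The other components of $\Phi$ are unchanged.
Thus $\Phi$ is equivariant with respect to a complex affine action of $\Gamma^r$, and
its local restrictions form a complex affine atlas of $M\times Y^r$.
The forms (\ref{coframe}) are non-zero multiples of the differentials of
the components of $\Phi$.
\end{proof}

For $M$ a point, $r=1$, $\A=\R$ and $f_1=1$, this is Inoue's complex structure on $Y$.
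There $w_1$ stays in the upper half-plane, and the same is true of the
corresponding coordinates in the generalization by Oeljeklaus and Toma \cite{OT}.
In Proposition~\ref{prop} the coordinate $w_i$ crosses the real axis along $\{f_i=0\}$,
that is, along the compact leaves of the foliation $\ker(df_i+f_i\nu_i)$.

To speak of homotopy classes, recall that a closed $d$-manifold $M$ is stably
parallelizable if and only if it has a trivialization $\phi:TM\oplus\R\to\R^{d+1}$.
The coframe of $Y$ identifies $T(M\times Y^r)$ with $TM\oplus\R^{4r}$, so
$\phi\oplus\mathrm{id}$ trivializes this bundle. We call an almost complex structure on
$M\times Y^r$ {\em $\phi$-constant} if it has constant coefficients in this trivialization.
The $\phi$-constant structures inducing a given orientation are homotopic to each other.
Their homotopy class does not depend on which line of $\R^{4r}$ is added to $TM$.

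\begin{theorem}\label{thm}
Let $M$ be a closed stably parallelizable manifold of dimension $d\ge1$.
Put $r=2d+2$ and
\[
\A=\{a\in\R^{r}\mid a_2-a_1=a_4-a_3=\dots=a_{r}-a_{r-1}\}.
\]
Then $M$ admits an $\A$-transversal, and the following hold.
\begin{itemize}
\item[(i)] $M\times T^{d+2}$ admits an affine structure.
\item[(ii)] If $d$ is even, $M\times Y^{2d+2}$ admits a complex affine structure.
Moreover, for any trivialization $\phi$ of $TM\oplus\R$, every $\phi$-constant
almost complex structure is homotopic to one which comes from a complex affine structure.
\end{itemize}
\end{theorem}

If $d$ is odd, (ii) applies to $M\times S^1$. So (A) has a positive answer
for stably parallelizable manifolds of any dimension, with a factor $N$
that depends only on the dimension.

\begin{remark}
The use of transversals to linear actions as a source of compact complex manifolds
goes back to Haefliger \cite{Ha}, L\'opez de Medrano and Verjovsky \cite{LV}, and
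Meersseman \cite{Me}, who considered holomorphic actions.
Real transversals give closed affine manifolds with diagonal holonomy. Examples of such manifolds
are due to Sullivan and Thurston \cite{ST}, and their structure was
studied by Benoist \cite{Be}. The new points here are that every stably parallelizable
manifold is a real transversal, and that a real transversal yields a compact complex manifold.
\end{remark}

\section{Proof of Theorem~\ref{thm}}
Put $D=d+1$. We will lay $M$ as a hypersurface in a rapidly rotating version of
Example~\ref{ex}(ii), transversely to one more linear flow.

Fix a trivialization $\phi:TM\oplus\R\to\R^D$. By Hirsch's theorem \cite{Hi}, every
bundle monomorphism $TM\to M\times\R^{d+1}$ is homotopic, through monomorphisms, to the
differential of an immersion. We apply it to $\phi|_{TM}$ and thicken the immersion
in the normal direction. This gives a local diffeomorphism
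\[
y=(y_1,\dots,y_D):U=M\times(-2,2)\to\R^D
\]
whose differential along $M\times\{0\}$ is homotopic to $\phi$.
Let $h:U\to(-2,2)$ be the projection, and put $h_j=\partial h/\partial y_j$ and
$U_1=M\times[-1,1]$. Since $dh\neq0$, there is $\delta>0$ such that
$\max_j|h_j|>\delta$ on $U_1$.

Put $\varphi=(\varphi_1,\dots,\varphi_D)=my$ for a large constant $m$.
By compactness we can choose $m$ so that each $p\in U_1$ has a neighborhood
$Q_p\subset U$ with the following properties. The map $\varphi$ sends $Q_p$
diffeomorphically onto the open cube of side $6$ centered at $\varphi(p)$, and
\begin{equation}
|h-h(p)|<1,\qquad |h_j-h_j(p)|<\delta\quad(\forall j)\qquad\textrm{on}\quad Q_p.
\label{small}
\end{equation}
We consider the vector field
\[
\xi=\sum_{j=1}^D\sin(2\pi\varphi_j)\,\frac{\partial}{\partial\varphi_j}
\]
on $U$. Our aim is a hypersurface $P\subset U$ which is diffeomorphic to $M$ and transverse to $\xi$.
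It will be a smoothed staircase approximating $M\times\{0\}$.

\medskip\noindent{\em A bump function.}
Define $\beta:\R\to[0,1]$ by $\beta(0)=1$, $\beta(s)=0$ for $|s|\ge1$, and
\[
\beta(s)=\left\{1+\exp\left(\frac1{1-|s|}-\frac1{|s|}\right)\right\}^{-1}
\qquad(0<|s|<1).
\]
This is a smooth even function which is non-decreasing on $[-1,0]$ and satisfies
\begin{equation}
\beta(s)+\beta(s-1)=1\qquad(0\le s\le1).
\label{unity}
\end{equation}
Hence the integer translates of $b(s_1,\dots,s_D)=\prod_j\beta(s_j)$ form a partition
of unity on $\R^D$. The function $q(s)=\sin(2\pi s)\beta'(s)/\beta(s)$ on $(-1,1)$ is
continuous and even, and
\[
q(s)=-\sin(2\pi s)\,\{1-\beta(s)\}\left\{\frac1{(1-s)^2}+\frac1{s^2}\right\}\qquad(0<s<1).
\]
Thus $q(s)\to+\infty$ as $s\to\pm1$, and $q$ is bounded below.
It follows that $\{\sum_jq(s_j)\le1\}$ is a compact subset of $(-1,1)^D$.
Fix $\E\in(0,1)$ smaller than the minimum of $b$ on this subset.
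For $v\in\Z^D$ we have $\xi\, b(\varphi-v)=b(\varphi-v)\sum_jq(\varphi_j-v_j)$ where
$b(\varphi-v)>0$, and $\xi\, b(\varphi-v)=0$ elsewhere. Therefore
\begin{equation}
\xi\, b(\varphi-v)\ge b(\varphi-v)\qquad\textrm{wherever}\quad b(\varphi-v)\le\E.
\label{bump}
\end{equation}

\medskip\noindent{\em The staircase.}
For $p\in U_1$ and $v\in\Z^D\cap\varphi(Q_p)$, put $c_p(v)=1$ if $h$ is positive at
the point of $Q_p$ over $v$, and $c_p(v)=0$ otherwise. Define
\[
g:U_1\to[0,1],\qquad g(p)=\sum_v c_p(v)\,b(\varphi(p)-v).
\]
Only those $v$ with $\max_j|\varphi_j(p)-v_j|<1$ contribute.
Let $p'$ be close to $p$, and let $\max_j|\varphi_j(p)-v_j|\le2$.
Then $Q_p$ and $Q_{p'}$ contain the same point over $v$,
namely the end point of the lift from $p'$ of the segment joining $\varphi(p')$ to $v$.
Thus near $p$ we have $g=\sum_vc_p(v)\,b(\varphi-v)$ with constant coefficients, and $g$ is smooth.

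Take a smooth odd function $\chi$ which vanishes on $[-\delta,\delta]$ and is positive on
$(\delta,\infty)$, and put $u=\sum_j\chi(h_j)\,\partial/\partial y_j$. We check three properties on $U_1$.
\begin{itemize}
\item[(a)] {\em $g=0$ on $M\times\{-1\}$ and $g=1$ on $M\times\{1\}$.}
Indeed, by (\ref{small}), all the $c_p(v)$ are $0$ in the first case and $1$ in the second.
\item[(b)] {\em $\xi g\ge g$ wherever $g\le\E$.}
At such a point every summand of $g$ is at most $\E$, so (\ref{bump}) applies to each of them.
\item[(c)] {\em $uh>0$ and $ug\ge0$.}
The first inequality holds since $uh=\sum_j\chi(h_j)h_j$ and $\max_j|h_j|>\delta$.
For the second, suppose that $h_j(p)>\delta$. By (\ref{small}) we have $h_j>0$ on $Q_p$,
so $c_p(v)$ is non-decreasing in $v_j$.
Take $l\in\Z$ with $l\le\varphi_j(p)\le l+1$, and write $v=(v',v_j)$, where $v'$ collects the other
components. From (\ref{unity}) we get
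\[
\frac{\partial g}{\partial\varphi_j}(p)=\beta'(\varphi_j(p)-l-1)
\sum_{v'}\{c_p(v',l+1)-c_p(v',l)\}\prod_{i\neq j}\beta(\varphi_i(p)-v_i)\ \ge0.
\]
In the same way $\partial g/\partial\varphi_j(p)\le0$ if $h_j(p)<-\delta$.
Hence every term of $ug$ is non-negative.
\end{itemize}
By (a) and (b), the set $P=\{g=\E\}$ is a closed hypersurface in the interior of $U_1$,
and $\xi$ is transverse to it.
For a small constant $\tau>0$, the vector field $u'=u+\tau\xi$ satisfies
$u'h>0$ on $U_1$ by (c), and $u'g\ge\tau\E>0$ on $P$ by (b) and (c).
Therefore $U_1$ is filled by trajectories of $u'$ running from $M\times\{-1\}$
to $M\times\{1\}$. Along each of them $g$ goes from $0$ to $1$, and it can cross the value $\E$
only upwards. So each trajectory meets $P$ exactly once, and transversely.
The flow of $u'$ thus gives a diffeomorphism $M\times\{-1\}\to P$, by which we identify $M$ with $P$.

\medskip\noindent{\em The transversal.}
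We define $F:P\to\R^{2D}=\R^r$ by
\[
f_{2j-1}=\cos\pi\varphi_j,\qquad f_{2j}=\sin\pi\varphi_j\qquad(1\le j\le D).
\]
Write the elements of $\A$ as $a_{2j-1}=\sigma_j-s$, $a_{2j}=\sigma_j+s$ with
$(s,\sigma)\in\R\times\R^D$. In particular $\dim\A=d+2$, and $\A$ has codimension $d$.
In the $j$-th coordinate plane of $\R^{2D}$ we use the
rotating frame $(\cos\pi\varphi_j,\sin\pi\varphi_j)$, $(-\sin\pi\varphi_j,\cos\pi\varphi_j)$.
In this frame the $j$-th pair of components of $B_p(X,a)$ in (\ref{B}) is
\begin{equation}
\bigl(\ \sigma_j-s\cos2\pi\varphi_j,\quad d\varphi_j(\pi X+s\xi)\ \bigr).
\label{frame}
\end{equation}
Suppose that all these pairs vanish. Then $\pi X+s\xi=0$, because $\varphi$ is a local diffeomorphism.
Since $X$ is tangent to $P$ and $\xi$ is not, we get $X=0$ and $s=0$, and then $\sigma=0$.
Thus $F$ is an $\A$-transversal.

The local diffeomorphism (\ref{dev}) takes the translations of the factor $\A$ to diagonal linear maps.
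Dividing by any lattice of $\A\cong\R^{d+2}$, we obtain (i).
The first assertion of (ii) follows from Proposition~\ref{prop}.

\medskip\noindent{\em The homotopy class.}
Let $d$ be even, and split $\R^r=\A\oplus\mathfrak b$.
Apart from the forms $\eta_i$, $\Re\zeta_i$ and $\Im\zeta_i$, the real coframe underlying
(\ref{coframe}) is the bundle isomorphism
\[
TP\oplus\A\oplus\mathfrak b\to\R^r\oplus\C^{d/2},\qquad
(X,a,a')\mapsto\bigl(B(X,a)+(a'_if_i)_i,\ \ell(a')\bigr).
\]
It is block triangular, hence homotopic to $B\oplus\ell|_{\mathfrak b}$.
The angles $\pi\varphi_j$ are real-valued functions on $P$, so the rotating frames are homotopic to
constant ones. We may also shrink the terms $s\cos2\pi\varphi_j$ in (\ref{frame}) to zero.
Up to homotopy and a constant matrix, $B$ is therefore the sum of the identity of $\R^D\ni\sigma$ and
\[
TP\oplus\R\to\R^D,\qquad (X,s)\mapsto d\varphi(X+s\xi).
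\]
Here we can replace $\xi$ by $u'$, since both point to the same side of $P$.
We then slide $P$ along $u'$ to $M\times\{-1\}$, replace $u'$ by the coordinate vector field of
the second factor of $U$, and slide to $M\times\{0\}$.
The result is $m\,dy$, which is homotopic to $\phi$.

Thus (\ref{coframe}) is homotopic to the composition of $\phi\oplus\mathrm{id}$ with a constant matrix,
and our complex structure is homotopic to a $\phi$-constant one.
If we replace $z_1$ by $\overline z_1$ in the map $\Phi$, we get another complex affine structure
with the same property and the opposite orientation.
These two represent both homotopy classes of $\phi$-constant structures. \qed

\section{Application}
We now apply Theorem~\ref{thm} to closed hypersurfaces of Euclidean space, and to
other regular level sets. All of these are stably parallelizable. Note that $Y$ is aspherical.

\subsection{Homotopy types of compact complex manifolds}
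The next result answers (B). It is a counterpart, for the higher homotopy groups,
of the theorem of Taubes on fundamental groups.

\begin{corollary}\label{retract}
Let $K$ be a finite connected simplicial complex, and let $k\ge2$.
There are a compact complex affine manifold $X$, an embedding $K\subset X$, and a
retraction $X\to K$ which induces isomorphisms $\pi_i(X)\cong\pi_i(K)$ for $2\le i\le k$.
Moreover $\pi_1(X)\cong\pi_1(K)\times\Gamma^r$ for some $r$.
\end{corollary}

\begin{proof}
Embed $K$ piecewise linearly in $\R^d$, where $d$ is even and $d>\dim K+k+1$.
Let $W\subset\R^d$ be a compact regular neighborhood of $K$ with smooth boundary.
The double $M=W\cup W'$ of $W$ is a closed hypersurface of $\R^{d+1}$, namely the smoothed boundary of
$W\times[-1,1]$. It retracts onto $W$ by folding, and hence onto $K$.

By general position, a map of a complex of dimension at most $k+1$ into $M$ can be pushed off
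the copy of $K$ in $W'$. The complement of this copy deformation retracts onto $W$.
So $K\subset M$ induces isomorphisms on $\pi_i$ for $i\le k$.
We put $X=M\times Y^{2d+2}$ and apply Theorem~\ref{thm}(ii).
\end{proof}

In particular, the cohomology ring of any finite complex, with any coefficients and
together with its cohomology operations, is a retract of that of a compact complex manifold.
For manifolds the retraction can be taken to be a bundle projection, as in the twistor construction,
and no condition on the base is needed.

\begin{corollary}
Every closed manifold $Z$ is the base of a smooth fiber bundle with a section whose total space is a
compact complex manifold.
\end{corollary}

\begin{proof}
Embed $Z$ in $\R^d$ with $d>\dim Z$ even, and let $E$ be the normal bundle.
The boundary $M$ of a tubular neighborhood of $Z$ in $\R^{d+1}$ is the sphere bundle of
$E\oplus\R$, which has a section. The required bundle is $M\times Y^{2d+2}\to M\to Z$.
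\end{proof}

\subsection{Aspherical complex manifolds}
We combine the theorem with the reflection group trick of Davis.

\begin{corollary}
Every finite aspherical simplicial complex is a retract of a compact aspherical complex manifold.
In particular, there is a compact aspherical complex manifold whose fundamental group has
unsolvable word problem.
\end{corollary}

\begin{proof}
Let $W\subset\R^d$ be a regular neighborhood of the complex as above, with $d$ even.
Triangulate $\partial W$ smoothly as a flag complex. The dual cells make $W$ a smooth manifold with corners,
with faces $W_1,\dots,W_n$. Glue $2^n$ copies of $W$, indexed by $\{\pm1\}^n$, by identifying
two copies along $W_i$ when their indices differ only in the $i$-th place.
Davis's theorem states that the result $M$ is a closed smooth manifold, and that it is aspherical when $W$ is
(\cite{Da1}, \cite[Chapter 11]{Da2}).

Take an open thickening $W^+$ of $W$, which is parallelizable. Take functions $\rho_i$ on $W^+$ with
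$W=\{\rho_i\ge0\ (\forall i)\}$ and $W_i=W\cap\{\rho_i=0\}$, such that at each point of $W$ the differentials of
the vanishing $\rho_i$ are independent. Then
\[
M=\{(w,s)\in W^+\times\R^n\mid s_i^2=\rho_i(w)\ (\forall i)\}
\]
is a regular level set in a parallelizable manifold. Hence $M$ is stably parallelizable.
The projection $M\to W$ has the continuous section $s_i=\sqrt{\rho_i(w)}$.
So $M\times Y^{2d+2}$ is a complex manifold with the required properties.
For the last assertion we use a finite aspherical $2$-complex whose fundamental group has
unsolvable word problem \cite{CM}.
\end{proof}

\subsection{Direct factors of affine manifolds}
For affine structures on products with a simply connected manifold, the hypothesis of
Theorem~\ref{thm} is also necessary.

\begin{corollary}
For a closed simply connected $d$-manifold $M$ the following are equivalent.
\begin{itemize}
\item[(i)] $M$ is stably parallelizable.
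\item[(ii)] $M\times T^{d+2}$ admits an affine structure.
\item[(iii)] $M\times N$ admits an affine structure for some closed manifold $N$.
\item[(iv)] $M\times N$ admits a complex affine structure for some closed manifold $N$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm}, applied to $M$ or to $M\times S^1$, (i) implies (ii) and (iv).
Each of these implies (iii). If (iii) holds, the tangent bundle of $M\times N$ is flat, and so
its restriction $TM\oplus\R^{\dim N}$ to the simply connected manifold $M\times\{*\}$ is trivial.
\end{proof}

\begin{remark}
The complex structures of this note have the global coframe (\ref{coframe}).
Conversely, any direct factor of a parallelizable manifold is stably parallelizable.
So Theorem~\ref{thm} determines exactly which closed manifolds are direct factors of
compact complex manifolds with topologically trivial tangent bundle.
The remaining case of (A) includes every manifold with a non-zero Pontryagin class.
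It cannot be reached by Proposition~\ref{prop}, and we do not know the answer there.
\end{remark}

\end{document}
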